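\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\md}{{\mathrm{md}}}
\newcommand{\Is}{{\mathrm{Is}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Isotropic Partition Functions and D-finite Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kappa$ be the partition function per site of the isotropic zero-field Ising model, or of the isotropic monomer--dimer model, on $\Z^d$. We prove that its high-temperature (respectively, low-activity) series is D-finite only for $d=1$, and that the internal energy (respectively, the dimer density) is algebraic only for $d=1$. This includes the Ising model on the simple cubic lattice.
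\end{abstract}

\maketitle

\section{}
Fix an integer $d\geq1$. For $L\geq3$ let $T_L$ be the graph with vertex set $(\Z/L\Z)^d$ in which two vertices are adjacent if they differ by a standard basis vector. Given a set $S$ of edges, we write $\deg_Sv$ for the number of edges in $S$ containing the vertex~$v$.

The {\it monomer--dimer} partition function~\cite{HL} is
$$
Z_L^{\md}(x)=\sum_Mx^{|M|},
$$
where $M$ runs over the {\it matchings} of $T_L$, the sets of edges with $\deg_Mv\leq1$ for all~$v$. It is the independence polynomial of the line graph of~$T_L$. The {\it Ising} partition function is
$$
Z_L^{\Is}(x)=\sum_Sx^{|S|},
$$
where $S$ runs over the sets of edges with $\deg_Sv$ even for all~$v$. Setting $x=\tanh K$ and multiplying by $(2\cosh^dK)^{L^d}$ gives the usual sum over spins, with no magnetic field and the same coupling $K$ on every edge.

For either model, each coefficient of $Z_L(x)^{1/L^d}$ is eventually independent of~$L$. The limit
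$$
\kappa(x):=\lim_{L\to\infty}Z_L(x)^{1/L^d}\in1+x\Z[[x]]
$$
is the {\it partition function per site}. For example, when $d=1$ we have
\begin{equation}
\label{d=1}
\kappa^{\md}=\tfrac12\left(1+\sqrt{1+4x}\right),\qquad\kappa^{\Is}=1.
\end{equation}
The first cases in which no formula is known are
\begin{align*}
\kappa^{\md}&=1+2x-5x^2+26x^3-172x^4+\cdots,&&d=2,\\
\kappa^{\Is}&=1+3x^4+22x^6+192x^8+2046x^{10}+\cdots,&&d=3.
\end{align*}

A power series is {\it algebraic} if it is algebraic over $\C(x)$. It is {\it D-finite} if it satisfies a non-trivial linear differential equation over $\C(x)$ or, equivalently, if its coefficients satisfy a linear recurrence with polynomial coefficients~\cite{Stanley}. We determine when $\kappa$ belongs to these classes.

\begin{theorem}
\label{main}
Let $\kappa$ be $\kappa^{\md}$ or $\kappa^{\Is}$. Then the four conditions below are equivalent.

1) The dimension $d$ is $1$.

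2) The series $\kappa$ is algebraic.

3) The series $\kappa$ is D-finite.

4) The series $\kappa'/\kappa$ is algebraic.
\end{theorem}

In particular, for $d\geq2$ the dimer density $x\kappa'/\kappa$ and the Ising internal energy $-d\,x-(1-x^2)\kappa'/\kappa$ are transcendental functions of~$x$.

\begin{remark}
We do not decide whether the free energy $\log\kappa$ is D-finite. For the Ising model with $d=2$ it is, by Onsager's formula~\cite{Onsager}, so the theorem does not exclude a formula of Onsager's type in the other cases.
\end{remark}

By~\eqref{d=1}, condition 1) implies 2), and 2) implies both 3) and 4). It remains to show that 3) and 4) fail for $d\geq2$. In \S\ref{models} we put the two models in a common form. After some preparation in \S\ref{rings} and \S\ref{tame}, we show in Proposition~\ref{comparison} that $\kappa^2$ is a determinant per site times a series that is algebraic modulo every power of~$2$. The absolute Galois group of $\F_2(x)$ can then be applied to $\kappa'/\kappa$, and in Proposition~\ref{final} we find that there are too many conjugates for a linear differential equation. Two further consequences of the argument are given in \S\ref{misc}.

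Algebraic partition functions do occur in two dimensions: Baxter's solution of the hard hexagon model is one~\cite{Joyce}. For our two models, the evidence against simple formulas has come mainly from computational complexity on general finite graphs~\cite{Jerrum} and from the anisotropic expansions introduced by Guttmann and Enting~\cite{GE}. Rigorous results have appeared recently. Tu~\cite{Tu} proves generic non-D-finiteness for the anisotropic cubic Ising model and points to the isotropic case as the main one left open. Li, Li, Qi and Sun~\cite{LLQS} obtain differential transcendence and non-D-finiteness results on the cubic lattice, for the free energy and for~$\kappa$. Luo and Tian~\cite{LT} treat the Ising model in a magnetic field. To our knowledge, all of these results require unequal couplings or a non-zero field, and for $d\geq2$ the only case of Theorem~\ref{main} previously within reach was the one solved by Onsager.

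In our proof the prime $2$ takes the place of the extra parameter. That permanents can be reduced to determinants modulo powers of~$2$ is due to Valiant~\cite{Valiant}; for hafnians see~\cite{HN}. Algebraicity modulo powers of~$2$ was found by Guttmann and Maillard~\cite{GM} for the susceptibility of the square-lattice Ising model. The idea of deducing transcendence from a $p$-adic character with infinite image appears in Voloch's work on the Tate period~\cite{Voloch}.

\section{}
\label{models}
From now on $d\geq2$. Call $\gamma=(\gamma_0,\ldots,\gamma_{2d})$ {\it admissible} if $\gamma_0=\gamma_1=1$ and $\gamma_2,\ldots,\gamma_{2d}$ are algebraic series in $2\Z[[z]]$. For such $\gamma$ put
$$
Z_L^\gamma(z):=\sum_S\wt(S),\qquad\wt(S):=z^{|S|}\prod_v\gamma_{\deg_Sv},
$$
where $S$ runs over all sets of edges of~$T_L$. The monomer--dimer model is the case $\gamma=(1,1,0,\ldots,0)$, with $z=x$.

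We recall why $\kappa^\gamma:=\lim(Z_L^\gamma)^{1/L^d}$ exists. Replace $z^{|S|}$ by a product of independent variables, one for each edge. Since the weight is multiplicative over connected components, only monomials with connected support occur in $\log Z_L^\gamma$, and their coefficients can be computed on that support. For $L$ large compared with~$n$, the connected subgraphs of $T_L$ with at most $n$ edges are, up to translation, those of~$\Z^d$, and each has $L^d$ translates. Hence the coefficients of $L^{-d}\log Z_L^\gamma$ stabilize. Each coefficient of $\kappa^\gamma$ lies in $\Z[1/L]$ for all large~$L$, and so is an integer.

\begin{proposition}
\label{ising}
There are rational functions $z(x)\in x+x^2\Z[[x]]$ and $R(x)\in1+x\Z[[x]]$, and an admissible~$\gamma$, such that
$$
\kappa^{\Is}(x)=R(x)\,\kappa^\gamma(z(x)).
$$
\end{proposition}
\begin{proof}
Attach to the edges independent signs $\varepsilon_e$, equal to $-1$ with probability $x/(1+x)$. Then
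$$
Z_L^{\Is}=(1+x)^{dL^d}\;\mathbb E\prod_v\frac12\Bigl(1+\prod_{e\ni v}\varepsilon_e\Bigr).
$$
Write $\varepsilon_e=b+2\xi_e$ with $b:=(1-x)/(1+x)$, so that $\mathbb E\,\xi_e=0$ and $\mathbb E\,\xi_e^2=x/(1+x)^2$. In the factor belonging to~$v$, a product of $j$ distinct variables $\xi_e$ with $e\ni v$ has coefficient
$$
c_0=\tfrac12(1+b^{2d}),\qquad c_j=2^{j-1}b^{2d-j}\quad(j\geq1).
$$
A term survives the expectation only if each edge is selected at both of its ends or at neither. Therefore
$$
Z_L^{\Is}=(1+x)^{dL^d}\sum_S\left(\frac x{(1+x)^2}\right)^{|S|}\prod_vc_{\deg_Sv}=R^{L^d}Z_L^\gamma(z),
$$
where
$$
R=(1+x)^dc_0,\qquad z=\frac{x\,c_1^2}{(1+x)^2c_0^2},\qquad\gamma_j=\frac{c_jc_0^{j-1}}{c_1^j}.
$$
Since $b\in1+2x\Z[[x]]$, both $c_0$ and $c_1$ lie in $1+x\Z[[x]]$. It follows that $x$ is an algebraic series in $z$ with integer coefficients and that $\gamma$ is admissible.
\end{proof}

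D-finiteness is preserved by algebraic substitutions and by multiplication by algebraic series~\cite{Stanley}. By the chain rule, so is the algebraicity of the logarithmic derivative. It is thus enough to disprove 3) and 4) for $\kappa^\gamma$. We fix an admissible $\gamma$ and write $Z_L$ and $\kappa$ for $Z_L^\gamma$ and~$\kappa^\gamma$.

We will compare $Z_L$ with $\det(I-zA)$, where $A$ is the adjacency matrix of~$T_L$. Let $a_n$ be the number of closed walks of length $n$ from the origin of~$\Z^d$, and set
$$
\Phi:=\sum_{n\geq0}a_nz^n,\qquad\delta:=\exp\Bigl(-\sum_{n\geq1}a_n\frac{z^n}n\Bigr),\qquad\theta:=z\frac d{dz}.
$$
Thus $\theta\delta/\delta=1-\Phi$. To avoid extracting $L^d$-th roots we use the sequence
$$
L_s:=s!+1,
$$
which tends to infinity in $\mathbb R$ and to $1$ in~$\Z_2$.

\begin{proposition}
\label{limits}
Let $L=L_s$ and $s\to\infty$. Then
$$
Z_L\to\kappa,\qquad\det(I-zA)\to\delta,\qquad\tr\,(I-zA)^{-1}\to\Phi,
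$$
in the sense that each coefficient converges in~$\Z_2$.
\end{proposition}
\begin{proof}
We have $\tr A^n=L^da_n$ for $L>n$. Hence, modulo any fixed power of $z$ and for large~$L$, the three series equal $\kappa^{L^d}$, $\delta^{L^d}$ and~$L^d\Phi$. Each coefficient of these is a polynomial in $L^d$ over~$\Q$, and $L_s^d\to1$ in~$\Z_2$.
\end{proof}

\section{}
\label{rings}
We need some rings that are familiar from $p$-adic Hodge theory~\cite{Fontaine}. Let $\cO$ be the $2$-adic completion of $\Z_2[[z]][z^{-1}]$, and let $\cE\subset\cO$ be the closure of the localization $\Z[z]_{(2)}$. These are complete discrete valuation rings with uniformizer $2$ and residue fields $\F_2((z))$ and $\F_2(z)$.

Let $\cR$ be the completion of the maximal unramified extension of~$\cO$, and let $\Omega\subset\cR$ be the closure of the maximal unramified extension of~$\cE$. The residue field of $\Omega$ is a separable closure of $\F_2(z)$, and the group
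$$
\Gamma:=\operatorname{Gal}\bigl(\F_2(z)^{\rm sep}/\F_2(z)\bigr)
$$
acts continuously on $\Omega$ by isometries, fixing~$\cE$. We write $F:=\Omega[1/2]$ for the field of fractions.

The derivation $\theta$ and the lift of Frobenius $\varphi\colon z\mapsto z^2$ extend uniquely from $\cO$ to a continuous derivation and a lift of Frobenius on~$\cR$. They preserve $\Omega$, because they preserve~$\cE$. By uniqueness they commute with $\Gamma$ on~$\Omega$, and $\theta\varphi=2\varphi\theta$. An element fixed by $\varphi$ reduces to $0$ or $1$ modulo~$2$. Subtracting, dividing by $2$ and repeating, we see that the fixed ring of $\varphi$ is~$\Z_2$.

The residue fields of $\cR$ and $\Omega$ both have the basis $1,z$ over their subfields of squares. Hence every element of $\cR$ is uniquely of the form $\varphi(g)+z\varphi(h)$, and for elements of $\Omega$ we have $g,h\in\Omega$. Define
$$
\psi\bigl(\varphi(g)+z\varphi(h)\bigr):=g.
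$$
This map is $\Z_2$-linear, commutes with $\Gamma$ on~$\Omega$, and sends $\sum b_nz^n\in\Z_2[[z]]$ to $\sum b_{2n}z^n$. From $\theta(\varphi(g)+z\varphi(h))=\varphi(2\theta g)+z\varphi(h+2\theta h)$ we obtain
\begin{equation}
\label{psi-theta}
\psi\theta=2\theta\psi.
\end{equation}

The power series to which we can apply $\Gamma$ form the ring
$$
\cA:=\Omega\cap\Z_2[[z]].
$$
A series in $\Z_2[[z]]$ belongs to $\cA$ if its double does, or if it is congruent to an element of $\cA$ modulo every power of~$2$. The {\it diagonal} of a series $\sum b_{m_0,\ldots,m_n}t_0^{m_0}\cdots t_n^{m_n}$ is $\sum_kb_{k,\ldots,k}z^k$.

\begin{proposition}
\label{diagonals}
The ring $\cA$ contains every series in $\Z_2[[z]]$ that is algebraic over $\Q_2(z)$. It also contains the diagonal of every rational power series with integer coefficients.
\end{proposition}
\begin{proof}
An algebraic series generates a finite extension of $\cE[1/2]$ inside $\cO[1/2]$. This extension has ramification index~$1$, and its residue extension is separable because $\F_2((z))$ is separable over~$\F_2(z)$. It is therefore unramified. By a theorem of Denef and Lipshitz~\cite{DL}, for every $r$ the diagonal of a rational series with coefficients in $\Z_2$ is congruent modulo $2^r$ to an algebraic series in $\Z_2[[z]]$. This gives the second statement.
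\end{proof}

\section{}
\label{tame}
Next we describe a class of sums over $T_L$ whose limits along $L_s$ lie in~$\cA$. A subset of $\N^n$ is {\it Presburger} if it can be defined by linear inequalities and congruences with fixed integer coefficients and moduli, using Boolean operations and quantifiers. We use three known facts, for which see Woods~\cite{Woods}.
\begin{enumerate}
\item[(P1)] Every Presburger set can be defined without quantifiers.
\item[(P2)] If $X\subseteq\N^n$ is Presburger, then $\sum_{m\in X}t^m$ is a rational function.
\item[(P3)] If $X\subseteq\N^n\times\N^k$ is Presburger with finite fibres over $\N^n$, then $p\mapsto\#\{u:(p,u)\in X\}$ is a piecewise quasi-polynomial. In particular, $\N^n$ is a finite disjoint union of Presburger sets on each of which this function is a polynomial with rational coefficients.
\end{enumerate}

Identify the vertices of $T_L$ with $\{0,\ldots,L-1\}^d$ and order them lexicographically. A condition on vertices $u_1,\ldots,u_n$ is {\it definable} if it is a Presburger condition on $L$ and their coordinates. Equality, adjacency and the order relation are definable. Let
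$$
G:=(I-zA)^{-1},
$$
a matrix with entries in $\Z[[z]]$. A function of $L\geq3$ and of vertices $u_1,\ldots,u_n$ of $T_L$ is {\it elementary} if it has the form
\begin{equation}
\label{elementary}
c\sum_{u_{n+1},\ldots,u_{n'}}\mathbf1_X(L,u_1,\ldots,u_{n'})\prod_{j=1}^kG(u_{p_j},u_{q_j}).
\end{equation}
Here $c\in\cA$, the condition $X$ is definable, and the data $c,X,n',k,p_j,q_j$ do not depend on~$L$.

We call a function $t$ {\it tame} if for every $r$ there is a finite $\Q_2$-linear combination $t'$ of elementary functions such that all values of $t-t'$, for all~$L$, lie in $2^r\Z_2[[z]]$. A product of elementary functions is elementary, and so is the sum of an elementary function over one of its arguments. Since the values of a tame function have bounded denominators, tame functions form a $\Q_2$-algebra. It is closed under summation over an argument and under $2$-adic limits that are uniform in $L$ and the vertices. In particular, products and traces of tame matrices are tame. An edge is regarded as a pair of adjacent vertices $u<v$, so edges may also be used as arguments.

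\begin{proposition}
\label{tame-limit}
Let $t(L)\in\Z_2[[z]]$ be a tame function with no vertex arguments. Then $t(L_s)$ converges coefficientwise to an element of~$\cA$.
\end{proposition}
\begin{proof}
By the two closure properties of $\cA$ noted in \S\ref{rings}, it suffices to treat~\eqref{elementary} with $n=0$ and $c=1$.

The entry $G(u,v)$ counts walks from $u$ to~$v$ by length. Sort the walks by the vector $m\in\N^{2d}$ recording the number of steps in each direction. Let $|m|$ be the length and $\Delta(m)\in\Z^d$ the total displacement. If $L>|m|$, such a walk leads from $u$ to $v$ exactly when
\begin{equation}
\label{wrap}
v-u-\Delta(m)\in\{-L,0,L\}^d,
\end{equation}
which is a Presburger condition on $(L,m,u,v)$. Doing this for each of the $k$ factors gives
$$
t(L)\equiv\sum_{m\in\N^N}\mu(m)\,\nu(L,m)\,z^{|m|}\pmod{z^L},\qquad N:=2dk.
$$
Here $\mu(m)$ is a product of $k$ multinomial coefficients, and $\nu(L,m)$ is the number of tuples $(u_1,\ldots,u_{n'})$ satisfying $X$ and the $k$ conditions~\eqref{wrap}.

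Fix $r$. By (P3), the function $\nu$ is given on each of finitely many Presburger sets by an expression $Q/D$, with $Q$ an integer polynomial and $D$ a positive integer. On such a set, $\nu$ modulo $2^r$ depends only on $(L,m)$ modulo~$2^rD$. So the level sets of $\nu$ modulo $2^r$ are Presburger.

Define these level sets without quantifiers, using (P1). For fixed $m$ and large~$s$, every inequality that involves $L$ is decided at $L=L_s$ by the sign of the coefficient of~$L$, and in every congruence we may replace $L_s$ by~$1$. Hence $\nu(L_s,m)$ is eventually constant modulo~$2^r$, and the level sets of the eventual value are Presburger subsets of~$\N^N$.

As $r$ is arbitrary, $t(L_s)$ converges coefficientwise. Modulo $2^r$ the limit is an integer combination of finitely many series
\begin{equation}
\label{hadamard}
\sum_{m\in X'}\mu(m)z^{|m|},\qquad X'\subseteq\N^N\text{ Presburger}.
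\end{equation}
The series $P_1=\sum_{m\in X'}t^m$ in the variables $t_1,\ldots,t_N$ is rational by (P2). The series $P_2=\sum_m\mu(m)t^m$ is a product of $k$ geometric series. With $T=t_0t_1\cdots t_N$, the diagonal of
$$
P_1(t_1,\ldots,t_N)\,P_2(T/t_1,\ldots,T/t_N)
$$
is~\eqref{hadamard}, which therefore lies in $\cA$ by Proposition~\ref{diagonals}. Thus the limit is congruent to an element of $\cA$ modulo every~$2^r$.
\end{proof}

\section{}
\label{pfaffian}
Two edges {\it cross} if their endpoints can be written as $u<v$ and $u'<v'$ with $u<u'<v<v'$. Let $\crs(M)$ be the number of crossing pairs in a matching~$M$. Attach a variable $w_e$ to each edge and consider the signed sum over all matchings
$$
Y(w):=\sum_M(-1)^{\crs(M)}\prod_{e\in M}w_e.
$$
Let $W$ and $J$ be the skew-symmetric matrices whose entries for $u<v$ are $J(u,v)=1$ and $W(u,v)=w_{uv}$, where $w_{uv}=0$ if $uv$ is not an edge. For each set $U$ of vertices of even size, the principal submatrix $J_U$ has Pfaffian~$1$. So the minor expansion of a Pfaffian (see~\cite{Stembridge}, and~\cite{GJL} for a use in the monomer--dimer problem) gives
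$$
Y(w)=\sum_U\operatorname{Pf}(W_U)\operatorname{Pf}(J_U)=\pm\operatorname{Pf}\begin{pmatrix}W&I\\-I&-J\end{pmatrix}.
$$
Squaring, we get
\begin{equation}
\label{Y-det}
Y(w)^2=\det H(w),\qquad H(w):=I-WJ.
\end{equation}

Write $Y$ and $H$ for the values at $w_e=z$ for all~$e$. For a function $h$ on matchings put
$$
\langle h\rangle:=\frac1Y\sum_M(-1)^{\crs(M)}z^{|M|}h(M).
$$
Since $Y$ is a unit of $\Z[[z]]$, this operation preserves congruences modulo~$2^r$. Let $n_e(M)$ be $1$ if $e\in M$ and $0$ otherwise.

\begin{proposition}
\label{tameness}
Each of the following is a tame function.
\begin{enumerate}
\item[(i)] The matrix $H^{-1}$ and the ratio $Y^2/\det(I-zA)$.
\item[(ii)] The function $(e_1,\ldots,e_j)\mapsto\langle n_{e_1}\cdots n_{e_j}\rangle$, for any fixed~$j$.
\item[(iii)] The ratio $Z_L/Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) At $w_e=z$, the $(u,v)$ entry of $WJ$ is $z$ times
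$$
\sum_{u'}A(u,u')J(u,u')J(u',v).
$$
This sum has $2d-A(u,v)$ non-zero terms, each equal to~$\pm1$. So it equals $A(u,v)+2B(u,v)$ for a tame matrix $B$ with integer entries. Hence
$$
H=I-zA-2zB=(I-zA)(I-2zGB).
$$
Together with~\eqref{Y-det} this gives
$$
H^{-1}=\sum_{j\geq0}(2z)^j(GB)^jG,\qquad
\frac{Y^2}{\det(I-zA)}=\sum_{j\geq0}(-2z)^j\sum_{u_1<\cdots<u_j}\det\bigl((GB)(u_p,u_q)\bigr)_{p,q=1}^j.
$$
In both series the $j$-th term is tame and takes values in $2^j\Z[[z]]$.

(ii) Splitting into the definable cases according to which of the edges coincide, and using $n_e^2=n_e$, we may assume that they are distinct. Then, with $\partial_e=\partial/\partial w_e$,
$$
\langle n_{e_1}\cdots n_{e_j}\rangle=z^j\,\frac{\partial_{e_1}\cdots\partial_{e_j}Y(w)}{Y(w)}\bigg|_{w=z}.
$$
The quotient is a universal polynomial in the derivatives of $\log Y(w)=\frac12\log\det H(w)$ with respect to these variables. As $H(w)$ is affine in~$w$, each such derivative is a fixed rational linear combination of traces of the form
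$$
\tr\bigl(H^{-1}(\partial_eH)\,H^{-1}(\partial_{e'}H)\cdots\bigr).
$$
For an edge $e$ with endpoints $u<v$, the $(u',v')$ entry of $\partial_eH$ is
$$
\mathbf1_{u'=v}\,J(u,v')-\mathbf1_{u'=u}\,J(v,v'),
$$
which is tame in $(u,v,u',v')$. The traces are therefore tame by~(i).

(iii) Call a function of $M$ {\it polynomial} if it is a finite sum of expressions
$$
\sum_{e_1,\ldots,e_j}t(e_1,\ldots,e_j)\,n_{e_1}\cdots n_{e_j}
$$
with $t$ tame and $j$ independent of~$L$. Such functions form a $\Q_2$-algebra, and by (ii) $\langle h\rangle$ is tame for each of them. It follows that $\langle h\rangle$ is tame whenever $h$ is congruent to a polynomial function modulo every~$2^r$.

Every set of edges is uniquely a vertex-disjoint union of a matching $M$ and a set $S$ none of whose components is a single edge. Since $\gamma_0=\gamma_1=1$, we obtain
$$
\frac{Z_L}Y=\bigl\langle(-1)^{\crs}\,g\bigr\rangle,\qquad
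g:=\sum_S\wt(S)\prod_{v:\,\deg_Sv>0}\Bigl(1-\sum_{e\ni v}n_e\Bigr),
$$
where $S$ runs over the sets just described. We check that both factors inside the bracket are polynomial modulo~$2^r$.

Crossing is a definable condition, so $\crs$ is polynomial, of degree two. Now
$$
(-1)^{\crs}=(1-2)^{\crs}\equiv\sum_{j<r}(-2)^j\binom{\crs}j\pmod{2^r},
$$
and the right hand side is polynomial.

In the sum defining $g$, every edge of $S$ contains a vertex of degree at least~$2$. If there are $j$ such vertices, then $|S|\leq2dj$, and $\wt(S)$ is divisible by $2^j$ because $\gamma$ is admissible. So modulo $2^r$ only sets with $|S|<2dr$ contribute. For a fixed size, list the edges of $S$ in lexicographic order. The condition on $S$ is definable, and $\wt(S)$ takes finitely many values in~$\cA$, each on a definable set. The factors $1-\sum_{e\ni v}n_e$ take only the values $0$ and~$1$, so their product may be taken over the $2|S|$ endpoints with repetitions. Hence the contribution of each size is polynomial.
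\end{proof}

\begin{proposition}
\label{comparison}
The series $\Phi$ and $\eta:=\kappa^2/\delta$ belong to~$\cA$. Consequently $f:=\theta\kappa/\kappa$ belongs to $\cA$ and
\begin{equation}
\label{f-formula}
2f=1-\Phi+\frac{\theta\eta}\eta.
\end{equation}
\end{proposition}
\begin{proof}
The function $\tr G$ is elementary, and
$$
\frac{Z_L^2}{\det(I-zA)}=\left(\frac{Z_L}Y\right)^2\frac{Y^2}{\det(I-zA)}
$$
is tame by Proposition~\ref{tameness}. By Proposition~\ref{limits} their limits along $L_s$ are $\Phi$ and~$\eta$, and these lie in $\cA$ by Proposition~\ref{tame-limit}. Having constant term~$1$, the series $\eta$ is a unit of~$\Omega$. Taking its logarithmic derivative gives~\eqref{f-formula}, so $2f$, and hence $f$, lies in~$\cA$.
\end{proof}

\section{}
\label{galois}
By~\eqref{f-formula}, the conjugates of $f$ are governed, up to logarithmic derivatives, by those of~$\Phi$. To find these we use the Dwork congruences proved by Mellit and Vlasenko~\cite[Thm.~1]{MV}. Let $p$ be a prime and let $\Lambda$ be a Laurent polynomial over $\Z_p$ whose Newton polytope has the origin as its only interior lattice point. Let $g(z)$ be the generating series of the constant terms of the powers of~$\Lambda$, and let $g_s$ be the sum of its terms of degree less than~$p^s$. Their theorem says that
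$$
\frac{g(z)}{g(z^p)}\equiv\frac{g_s(z)}{g_{s-1}(z^p)}\pmod{p^s\Z_p[[z]]},\qquad s\geq1.
$$
Taking $p=2$ and $\Lambda=\sum_{i=1}^d(t_i+t_i^{-1})$ we get
\begin{equation}
\label{dwork}
\Phi/\varphi(\Phi)\in\cE.
\end{equation}

\begin{proposition}
\label{character}
There is a continuous character $\chi\colon\Gamma\to\Z_2^\times$ such that $\sigma\Phi=\chi(\sigma)\Phi$ for all $\sigma\in\Gamma$. Its image is infinite.
\end{proposition}
\begin{proof}
By~\eqref{dwork} the unit $\sigma\Phi/\Phi$ is fixed by~$\varphi$, so it lies in~$\Z_2^\times$. This proves the first statement.

The second is where we use $d\geq2$. The group of signed permutations, of order $2^jj!$, acts freely on the closed walks from the origin of $\Z^j$ that take a step along each of the $j$ axes. Let $B_j\in\Z[[z]]$ count the orbits by length, with $B_0=1$. Then
$$
\Phi=\sum_{j=0}^d\binom dj2^jj!\,B_j.
$$
The corresponding series in dimension one is $\Phi_1:=1+2B_1=(1-4z^2)^{-1/2}$. It lies in $\cA$, and $\sigma\Phi_1=\pm\Phi_1$ for all~$\sigma$. We have
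$$
\Phi-\Phi_1^d=\sum_{j=2}^d\binom dj2^j\bigl(j!\,B_j-B_1^j\bigr).
$$
Let $v_2$ be the $2$-adic valuation and put $m:=v_2(2d(d-1))\geq2$. The integer
$$
\binom dj2^j=d(d-1)\binom{d-2}{j-2}\frac{2^j}{j(j-1)}
$$
has valuation $m$ for $j=2$. For $j\geq3$ its valuation is at least $m+1$, since $j-v_2(j(j-1))\geq2$. Therefore
$$
\rho:=\Phi/\Phi_1^d\equiv1+2^mB_1^2\pmod{2^{m+1}}.
$$

Now $B_1^2+B_1=z^2/(1-4z^2)\equiv z^2$ modulo~$2$. The equation $X^2+X=z^2$ has no root in $\F_2(z)$: a root would be a polynomial of degree one, and neither $z$ nor $z+1$ is a root. So some $\sigma\in\Gamma$ satisfies $\sigma B_1\equiv B_1+1$ modulo~$2$. For this~$\sigma$,
$$
\pm\chi(\sigma)=\frac{\sigma\rho}\rho\equiv1+2^m\pmod{2^{m+1}}.
$$
The group $1+4\Z_2$ is torsion-free, so $\chi(\sigma)$ has infinite order.
\end{proof}

It follows that no non-zero multiple of $\Phi$ is a logarithmic derivative in~$F$. We prove a little more, for use in \S\ref{misc}.

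\begin{proposition}
\label{not-dlog}
Let $y\in F^\times$ and $\lambda,c\in\Z_2$. If
$$
\psi^s\left(\frac{\theta y}y-\lambda\Phi-c\right)\to0\quad\text{in }\Omega\text{ as }s\to\infty,
$$
then $\lambda=0$.
\end{proposition}
\begin{proof}
After multiplying by a power of $2$ we may assume that $y$ is a unit of~$\Omega$. Its reduction modulo $2$ is fixed by a subgroup of finite index in~$\Gamma$. By Proposition~\ref{character} this subgroup contains an element $\tau$ with $\chi(\tau)\neq1$. Since $\tau y/y\in1+2\Omega$, the series $h:=\log(\tau y/y)$ converges in~$\Omega$. Applying $\tau-1$ to the hypothesis gives
$$
\psi^s\theta h-\lambda(\chi(\tau)-1)\,\psi^s\Phi\to0.
$$
By~\eqref{psi-theta} the first term is divisible by~$2^s$. On the other hand $\psi^s\Phi=\sum_na_{2^sn}z^n$ has constant term~$1$, so it is a unit for every~$s$. Hence $\lambda(\chi(\tau)-1)=0$.
\end{proof}

\begin{corollary}
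\label{independence}
Let $\sigma_0,\ldots,\sigma_n\in\Gamma$ and $k_0,\ldots,k_n\in\Z$. If $\sum_jk_j\,\sigma_jf=\theta y/y$ for some $y\in F^\times$, then $\sum_jk_j\chi(\sigma_j)=0$.
\end{corollary}
\begin{proof}
By~\eqref{f-formula}, the logarithmic derivative of $y^{-2}\prod_j(\sigma_j\eta)^{k_j}$ is
$$
\Bigl(\sum_jk_j\chi(\sigma_j)\Bigr)\Phi-\sum_jk_j.
$$
Now apply Proposition~\ref{not-dlog}.
\end{proof}

In view of \S\ref{models}, the next statement completes the proof of Theorem~\ref{main}.

\begin{proposition}
\label{final}
For $d\geq2$ and every admissible $\gamma$, the series $f$ is not algebraic and the series $\kappa$ is not D-finite.
\end{proposition}
\begin{proof}
Both series have rational coefficients, so an algebraic or linear differential equation over $\C(z)$ would give one over~$\Q(z)$. Choose an infinite sequence $\sigma_0,\sigma_1,\ldots$ in $\Gamma$ on which $\chi$ takes distinct values. By Corollary~\ref{independence}, for $i\neq j$ the difference $\sigma_if-\sigma_jf$ is not of the form $\theta y/y$ with $y\in F^\times$. In particular it is not zero. Thus $f$ has infinitely many conjugates under automorphisms fixing $\Q(z)$, and it is not algebraic.

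Suppose that $\cL\kappa=0$ for a non-zero operator $\cL\in\Q(z)[\theta]$ of order~$n$. Dividing with remainder shows that $\theta-f$ is a right factor of $\cL$ over the field $\Q(z,f,\theta f,\ldots)\subset F$. The group $\Gamma$ commutes with $\theta$ and fixes~$\cL$, so each $\theta-\sigma_jf$ is a right factor of $\cL$ in~$F[\theta]$. The left $F[\theta]$-module $F[\theta]/F[\theta]\cL$, which has dimension $n$ over~$F$, therefore has all the one-dimensional modules
$$
F[\theta]/F[\theta](\theta-\sigma_jf),\qquad j=0,1,\ldots,
$$
as quotients. Two of these are isomorphic only if $\sigma_if-\sigma_jf$ is a logarithmic derivative in~$F$, so they are pairwise non-isomorphic. This contradicts the Jordan--H\"older theorem.
\end{proof}

\section{}
\label{misc}
We close with two strengthenings of the transcendence of~$\kappa$. As before, $d\geq2$.

\medskip
1) No algebraic combination of D-finite series with rational coefficients equals~$\kappa$. This excludes, for instance, ratios of diagonals of rational functions, a class of series considered in~\cite{GM}.

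\begin{proposition}
The series $\kappa^{\md}$ and $\kappa^{\Is}$ are transcendental over the field generated by all D-finite series in~$\Q[[x]]$.
\end{proposition}
\begin{proof}
By Proposition~\ref{ising} we may work with $\kappa=\kappa^\gamma$ in the variable~$z$. Suppose that $\kappa$ is algebraic over $\Q(z,g_1,\ldots,g_l)$, where the $g_i\in\Q[[z]]$ are annihilated by a common operator $\cL\in\Q(z)[\theta]$ of order~$n$. The image of $\chi$ is an infinite compact group, hence uncountable. So we can choose $\sigma_0,\ldots,\sigma_n\in\Gamma$ such that the $\chi(\sigma_j)$ are linearly independent over~$\Z$.

Let $D\subset\Q((z))$ be the differential field generated by $z$, $\kappa$ and the~$g_i$. Differential fields of characteristic zero can be amalgamated. Hence there are a differential field $U\supseteq F$ and differential embeddings $\iota_j\colon D\to U$ that agree with $\sigma_j$ on $\Q(z,f,\theta f,\ldots)$. Let $C$ be the field of constants of~$U$. All the $\iota_j(g_i)$ lie in the kernel of $\cL$ on~$U$, which has dimension at most $n$ over~$C$. The $n+1$ elements $\kappa_j:=\iota_j(\kappa)$ are therefore algebraically dependent over $C(z)$, and so over the compositum~$FC$.

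We now use the Kolchin--Ostrowski theorem~\cite{Kolchin}: in an extension of differential fields with no new constants, if non-zero elements whose logarithmic derivatives lie in the base field are algebraically dependent over it, then some non-trivial product of integer powers of them lies in the base field. Since $\theta\kappa_j/\kappa_j=\sigma_jf$, there are integers $k_j$, not all zero, such that the equation
$$
\theta y=\Bigl(\sum_jk_j\,\sigma_jf\Bigr)y
$$
has a non-zero solution in~$FC$. Extending the constants does not change the dimension of the solution space of a linear equation, so there is a non-zero solution in~$F$. Corollary~\ref{independence} gives $\sum_jk_j\chi(\sigma_j)=0$, contrary to the choice of the~$\sigma_j$.
\end{proof}

\medskip
2) The transcendence of $\kappa$ is already visible in the parity of its coefficients.

\begin{proposition}
\label{mod2}
The reductions of $\kappa^{\md}$ and $\kappa^{\Is}$ modulo $2$ are transcendental over~$\F_2(x)$.
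\end{proposition}
\begin{proof}
The rational functions in Proposition~\ref{ising} reduce to rational functions modulo~$2$, so again it is enough to treat $\kappa=\kappa^\gamma$. If its reduction is algebraic over $\F_2(z)$, then it is separable, and there is a unit $y\in\Omega$ with $\kappa/y\in1+2\cR$. Put $h:=\log(\kappa/y)\in\cR$ and $y_1:=\eta/y^2\in\Omega$. By~\eqref{f-formula},
$$
\frac{\theta y_1}{y_1}-\Phi+1=2\theta h.
$$
Since $\psi^s\theta h\to0$ by~\eqref{psi-theta}, this contradicts Proposition~\ref{not-dlog}.
\end{proof}

This applies to any model that agrees with one of ours modulo~$2$. For example, the high-temperature expansion of the isotropic $q$-state Potts model on $T_L$ is, up to an elementary factor,
$$
\sum_SP_S(q)\,x^{|S|},\qquad x=\frac{e^K-1}{e^K+q-1},
$$
where $P_S\in\Z[q]$ is the flow polynomial of the subgraph~$S$. The value $P_S(2)$ is $1$ if all degrees in $S$ are even and $0$ otherwise. So for even $q$ the sum is congruent to $Z_L^{\Is}$ modulo~$2$, and taking the limit along $L_s$ gives the same congruence for the partition functions per site. An algebraic series with integer coefficients has algebraic reduction. By Proposition~\ref{mod2}, the partition function per site of the Potts model on $\Z^d$ is therefore transcendental for every even $q$ and every $d\geq2$.

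\end{document}
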